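\documentclass[letterpaper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\Af}{\mathbb{A}_{\mathrm f}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\bsl}{\backslash}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Gal}{Gal}
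\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Curves of large genus dominated by Shimura curves over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a curve of large genus dominated by a Shimura curve over a totally real field is itself a Shimura curve, and that the map is the natural projection. The bound on the genus is explicit, and depends only on the norms of two primes at which the quaternion algebra splits. As a consequence, the finiteness conjecture of Qiu and Zhang for such curves holds in all but finitely many genera.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{}
Let $F$ be a totally real number field. Let $B$ be a quaternion algebra over $F$ that splits at exactly one archimedean place, through which we view $F$ inside $\BC$. Every compact open subgroup $K\subset B^\times(\Af)$ gives a smooth projective Shimura curve $X_K$ over $F$. A curve over $F$ is \emph{$B$-modular} if it is dominated by some $X_K$. Qiu and Zhang \cite{QZ} found a representation theoretic criterion for the modified diagonal cycle of such a curve to vanish, and used it to exhibit plane quartics without automorphisms for which the cycle vanishes. They also predicted that $B$-modular curves are scarce.

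\begin{conj}[{\cite[Conjecture 4.1.1]{QZ}}]\label{conj}
For fixed $B$ and $g\geq 2$, the $B$-modular curves of genus $g$ are finite in number.
\end{conj}

We count curves by the isomorphism classes over $\BC$ of their geometric components, since otherwise twists give trivial counterexamples (Remark \ref{twists}).

For the curves $X_1(N)$, the question goes back to Baker, Gonz\'alez-Jim\'enez, Gonz\'alez and Poonen \cite{BGGP}. They proved finiteness when the differentials of the curve come from the new subspace, and also under various restrictions on $N$. Their main tool is the $q$-expansion, which does not exist when $F\neq\BQ$. A sharper question is to describe the maps themselves. The obvious ones are the quotient maps by larger Fuchsian groups. For $X_0(p)$, Derickx and Orli\'c \cite[Conjecture 1.5]{DO} conjecture that there are no others onto curves of genus at least $2$.

In this paper we show, for every $F$, $B$ and $K$, that the obvious maps are the only ones onto curves of large genus (Theorem \ref{main}). This proves Conjecture \ref{conj} for all large $g$ (Theorem \ref{finite}). We do not settle the finitely many remaining genera.

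\subsection{}
Let $X_K^0=\Gamma_K\bsl\BH^*$ be the neutral component of $X_K(\BC)$. Here $\Gamma_K\subset\PSL_2(\BR)$ is the image of the group of elements of $B^\times\cap K$ with totally positive norm, and $\BH^*$ is the upper half plane together with the cusps, if there are any. The curve $X_K^0$ is defined over the maximal abelian extension $F^{\ab}$ of $F$.

Choose two finite places $v_1,v_2$ of $F$ at which $B$ splits, with distinct odd residue characteristics. Let $q_1,q_2$ be the cardinalities of their residue fields, and put
$$g_0(q_1,q_2)=4\cdot 10^4\,(q_1q_2)^{20}.$$
The level $K$ may be arbitrary at every place, including $v_1$ and $v_2$.

\begin{thm}\label{main}
Let $f:X_K^0\to C$ be a nonconstant morphism to a complex curve of genus at least $g_0(q_1,q_2)$. Assume one of the following:
\begin{itemize}
\item[(a)] $C$ and $f$ are defined over $kF^{\ab}$, where $k/F$ is a finite Galois extension in which $v_1$ and $v_2$ split completely (for instance $k=F$);
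\item[(b)] the Jacobian of $C$ has no nonzero isogeny factor of CM type.
\end{itemize}
Then there are a discrete subgroup $\Gamma\subset\PSL_2(\BR)$ containing $\Gamma_K$ and an isomorphism $C\simeq\Gamma\bsl\BH^*$ under which $f$ is the natural projection.
\end{thm}

Thus $C$ is a Shimura curve over $\BC$ in the sense of \cite{Qiu}. In particular, in large genus, the search for vanishing modified diagonal cycles on $B$-modular curves reduces to the case of Shimura curves, which is studied there. We have not tried to optimize $g_0$.

\subsection{}
Since $g_0$ does not otherwise depend on $F$ or $B$, we get a finiteness theorem in which they vary.

\begin{thm}\label{finite}
Let $q_1,q_2$ be powers of distinct odd primes and let $g\geq g_0(q_1,q_2)$. Let $(F,B)$ run over all pairs such that $B$ splits at a place of norm $q_1$ and at a place of norm $q_2$. Then, up to isomorphism, only finitely many complex curves of genus $g$ occur as geometric components of $B$-modular curves.

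In particular, for every $F$ and $B$, Conjecture \ref{conj} holds for all sufficiently large $g$.
\end{thm}

Both theorems are proved in \S\ref{ss:proofs}.

\subsection{}
Here is the idea of the proof. If a Hecke correspondence preserves the differentials coming from $C$, then it commutes with $f^*f_*$ on the Jacobian. If its degree is small compared to the genus of $C$, the gonality bound \cite{Abr} forces the two to commute as correspondences. Arguments of this kind were used for automorphisms of modular curves by Kenku--Momose \cite{KM} and Dose--Lido--Mercuri \cite{DLM}. One can then conclude with invariant measures, following an idea of Clozel--Ullmo \cite{CU}. But the usual Hecke operators require a small prime not dividing the level, and there may be none.

The key point is that the Bernstein centre supplies a substitute at every level, of degree bounded in terms of the residue field alone (Proposition \ref{local}). If its support generates a noncompact group, the argument above goes through. Otherwise $f$ descends to a lower level. We lower the level as far as possible at $v_1$, and separately at $v_2$. Hurwitz's bound on automorphisms shows that the two resulting curves cannot both be small.

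\subsection*{Notations and conventions}
Complex curves are smooth, projective and connected. Representations of $p$-adic groups are smooth and complex. We write $B^1$ for the group of elements of norm one, and $G_L$ for the absolute Galois group of a number field $L\subset\BC$.

A correspondence on a complex curve $X$ is a $\BZ$-linear combination $D$ of irreducible curves in $X\times X$ that dominate both factors. It sends a point $x$ to a divisor $D(x)$. It acts on meromorphic functions by $(D\phi)(x)=\sum_{y\in D(x)}\phi(y)$, and likewise on differential forms. The action on $\BC(X)$ is faithful, and we write products of correspondences as products of operators. Transposition reverses products, and gives the adjoint operator on $H^0(X,\Omega^1)$.

\section{Central Hecke operators of bounded degree}

This section is purely local. For every compact open subgroup of $\SL_2$, we construct a nontrivial Hecke operator of bounded degree that acts by a scalar on each irreducible representation of $\GL_2$.

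\subsection{The statement}
Let $F_v$ be a non-archimedean local field with ring of integers $\cO$, uniformizer $\varpi$, and residue field of odd cardinality $q$. Let $H=\SL_2(F_v)$ and let $U\subset H$ be a compact open subgroup.

A \emph{Hecke function of level $U$} is a compactly supported bi-$U$-invariant function $t:H\to\BZ$ such that $t(h^{-1})=t(h)$. Put
$$\|t\|=\sum_{h\in H/U}|t(h)|,\qquad T_t=\sum_{h\in H/U}t(h)\,h .$$
The operator $T_t$ acts on the $U$-invariants of any $H$-module.

\begin{prop}\label{local}
For every $U$ there is a Hecke function $t$ of level $U$ such that
\begin{itemize}
\item[(1)] $\|t\|\leq q^{18}$;
\item[(2)] the support of $t$ is not contained in $U$;
\item[(3)] $T_t$ acts by a scalar on $\sigma^U$, for every irreducible representation $\sigma$ of $\GL_2(F_v)$.
\end{itemize}
\end{prop}

The assertion is invariant under conjugation by $\GL_2(F_v)$, so we first put $U$ in good position. For $n\geq1$, let $U(n)$ be the kernel of $\SL_2(\cO)\to\SL_2(\cO/\varpi^n)$. Let $m\geq1$ be the least integer such that $U$ contains a $\GL_2(F_v)$-conjugate of $U(m)$.

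\begin{lem}
After conjugating $U$, we have $U(m)\subset U\subset\SL_2(\cO)$.
\end{lem}
\begin{proof}
The conjugates $U_x(m)$ of $U(m)$ are indexed by the vertices $x$ of the Bruhat--Tits tree. If $y$ lies between $x$ and $x'$, the Iwahori factorization along an apartment through these vertices shows that $U_y(m)$ lies in the group generated by $U_x(m)$ and $U_{x'}(m)$. So the set of $x$ with $U_x(m)\subset U$ is convex. It is also nonempty and $U$-stable. Since $U$ has finite orbits and acts without inversions, it fixes a vertex of this set.
\end{proof}

From now on we assume $U(m)\subset U\subset\SL_2(\cO)$.

\subsection{The case $m\geq4$}
Let $n=m-2\geq2$ and $\fg=\mathfrak{sl}_2(\cO)$. The map
$$\lambda:U(n)\to\fg/\varpi^2\fg,\qquad h\mapsto\varpi^{-n}(h-1)\bmod\varpi^2$$
is a homomorphism with kernel $U(m)$. It is surjective: for $Y\in\fg$, the Cayley transform
$$c(Y)=(1+\varpi^nY/2)(1-\varpi^nY/2)^{-1}$$
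lies in $U(n)$, and $\lambda(c(Y))=Y$. Fix an additive character $\psi$ of $F_v$ that is trivial on $\cO$ but not on $\varpi^{-1}\cO$. The trace form on $\fg$ is perfect because $q$ is odd. So the characters of $U(n)/U(m)$ are
$$\chi_\xi(h)=\psi\left(\varpi^{-2}\tr(\xi\lambda(h))\right),\qquad\xi\in\fg/\varpi^2\fg .$$
The next lemma is the usual intertwining argument, as in \cite{How}.

\begin{lem}\label{intertwine}
If $\chi_\xi$ and $\chi_\eta$ occur in the same irreducible representation $\sigma$ of $\GL_2(F_v)$, then $\det\xi=\det\eta$ in $\cO/\varpi^2$.
\end{lem}
\begin{proof}
Lift $\xi,\eta$ to $\fg$. Let $w\neq0$ be a $\chi_\eta$-eigenvector. Its translates span $\sigma$, so some $\sigma(b)w$ has nonzero projection to the $\chi_\xi$-eigenspace. Then $\chi_\xi(h)=\chi_\eta(b^{-1}hb)$ for $h\in U(n)\cap bU(n)b^{-1}$. Taking $h=c(Y)$, we get
$$\tr\left((\xi-b\eta b^{-1})Y\right)\in\varpi^2\cO\qquad\text{for all }Y\in\fg\cap b\fg b^{-1}.$$
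The dual lattice of $\fg\cap b\fg b^{-1}$ is $\fg+b\fg b^{-1}$. Hence $\xi+\varpi^2Y_1=b(\eta+\varpi^2Y_2)b^{-1}$ for some $Y_1,Y_2\in\fg$. Now take determinants.
\end{proof}

Let $\fa\subset\fg/\varpi^2\fg$ be the additive group of those $\xi$ for which $\chi_\xi$ is trivial on $U\cap U(n)$. It is the dual of the finite abelian group $A=U(n)/(U\cap U(n))$, and its annihilator is $\lambda(U\cap U(n))$. Put
$$\fa_0=\{\xi\in\fa:\det\xi=0\text{ in }\cO/\varpi^2\}.$$

\begin{lem}\label{proper}
We have $\fa_0\neq\fa$.
\end{lem}
\begin{proof}
Suppose that $\fa_0=\fa$. As $U\not\supset U(m-1)$, some $\xi\in\fa$ is nonzero modulo $\varpi$. Its reduction is not a scalar, so it has a cyclic vector. Since $\tr\xi=\det\xi=0$, we may conjugate by $\GL_2(\cO)$ and assume $\xi=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$.

Let $\eta=\left(\begin{smallmatrix}a&b\\c&-a\end{smallmatrix}\right)\in\fa$. From $\det\eta=\det(\eta+\xi)=0$ we get $c=0$ and $a^2=0$ in $\cO/\varpi^2$, so $\varpi\mid a$. Therefore the annihilator of $\fa$ contains all $\left(\begin{smallmatrix}x&y\\0&-x\end{smallmatrix}\right)$ with $\varpi\mid x$. It follows that $U$ contains
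$$\left\{h\in H:\ h-1\in\begin{pmatrix}\varpi^{m-1}\cO&\varpi^{m-2}\cO\\ \varpi^{m}\cO&\varpi^{m-1}\cO\end{pmatrix}\right\}.$$
This is the conjugate of $U(m-1)$ by $\diag(\varpi^{-1},1)$, which contradicts the minimality of $m$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local} for $m\geq4$]
The group $U$ normalizes $U(n)$. Let $t$ vanish outside the group $U(n)U$, and set
$$t(hu)=\sum_{\xi\in\fa_0}\chi_\xi(h),\qquad h\in U(n),\ u\in U.$$
The set $\fa_0$ is stable under conjugation by $U$, so $t$ is bi-$U$-invariant. It is also stable under multiplication by integers prime to $q$. So $t(h^{-1})=t(h)$, and the values of $t$ are Galois invariant algebraic integers, hence integers. We have $\|t\|\leq|\fa|^2\leq q^{12}$, which gives (1).

As a function on $A$, $t$ is the Fourier transform of the characteristic function of $\fa_0$. The latter is not constant on $\fa$, by Lemma \ref{proper} and because $0\in\fa_0$. This gives (2).

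Finally, on $\sigma^U\subset\sigma^{U\cap U(n)}$, the operator $T_t$ is $|\fa|$ times the projection to the sum of the $\chi_\xi$-eigenspaces with $\xi\in\fa_0$. By Lemma \ref{intertwine}, this projection is zero or the identity. This gives (3).
\end{proof}

\subsection{The case $m\leq3$}
Now $U(3)\subset U\subset\SL_2(\cO)$. We use an element of the Bernstein centre \cite{Ber} given by a function of the trace; compare \cite{MT}. Let
$$\varphi=q\cdot\mathbf 1_{\varpi^{-1}\cO}-\mathbf 1_{\varpi^{-2}\cO},\qquad\Phi(h)=\varphi(\tr h).$$
The integral of $\varphi$ over every coset of $\varpi^{-2}\cO$ is zero. Write $|h|$ for the largest absolute value of an entry of $h\in H$, where $|\varpi|=q^{-1}$. We use the Haar measure on $H$ for which $U(3)$ has volume $1$.

\begin{lem}\label{essential}
If $j\geq1$ and $|h|\geq q^{j+2}$, then $\int_{U(j)}\Phi(hu)\,du=0$.
\end{lem}
\begin{proof}
Let $|h|=q^r$. The reduction of $\varpi^rh$ modulo $\varpi$ is nonzero and singular, so it is not a scalar. Since $\mathfrak{sl}_2(\cO)$ is spanned by nilpotent elements, one of them, say $Y$, satisfies $|\tr(hY)|=q^r$. Then $|\tr(huY)|=q^r$ for all $u\in U(j)$. As $s$ runs over $\varpi^j\cO$, the quantity
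$$\tr(hu(1+sY))=\tr(hu)+s\tr(huY)$$
is uniformly distributed on a coset of $\varpi^{j-r}\cO\supset\varpi^{-2}\cO$. So $u\mapsto\Phi(hu)$ has mean zero on each left coset of the subgroup $1+\varpi^j\cO Y$ of $U(j)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local} for $m\leq3$]
Put $t(h)=\int_U\Phi(hu)\,du$. Since $\Phi$ is invariant under conjugation and inversion, $t$ is bi-$U$-invariant and $t(h^{-1})=t(h)$. By Lemma \ref{essential}, $t(h)=0$ if $|h|>q^4$. If $|h|\leq q^4$, then $\Phi$ is constant on $hU(3)$, because $\varphi$ is periodic modulo $\varpi^{-1}\cO$. So $t$ takes integer values.

The set $\{|h|\leq q^4\}$ consists of $1+q+\dots+q^8$ cosets of $\SL_2(\cO)$. Also $|\varphi|\leq q-1$ and $[\SL_2(\cO):U(3)]\leq q^9$. This gives (1). For $h=\diag(\varpi,\varpi^{-1})$ we have $\Phi=q-1$ on $hU$, so $t(h)\neq0$. This gives (2).

For $w\in\sigma$ fixed by $U(j)$, define
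$$zw=\int_\Omega\Phi(h)\sigma(h)w\,dh,$$
where $\Omega\subset H$ is a compact right $U(j)$-invariant set containing $\{|h|\leq q^{j+1}\}$. By Lemma \ref{essential}, this is independent of $\Omega$, and hence of $j$. As $\Phi$ is invariant under conjugation by $\GL_2(F_v)$, the operator $z$ commutes with $\GL_2(F_v)$. By Schur's lemma it is a scalar. On $\sigma^U$ we have $z=T_t$. This gives (3).
\end{proof}

\section{Curves dominated by a Shimura curve}

In this section we regard a curve dominated by a Shimura curve as a subfield of the function field of the tower. We attach a volume to it, and describe the automorphic structure of its differentials.

\subsection{The tower and its Hecke correspondences}\label{ss:tower}
For a compact open subgroup $N\subset B^1(\Af)$, let $\Gamma(N)$ be the image of $B^1\cap N$ in $\PSL_2(\BR)$, and let $X(N)=\Gamma(N)\bsl\BH^*$. Every $\Gamma_K$ contains some $\Gamma(N)$, and the converse holds by Chevalley's theorem on congruence subgroups of units \cite{Che}. Put
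$$\cM=\bigcup_N\BC(X(N)),\qquad V=\bigcup_NH^0(X(N),\Omega^1).$$
The group $B^1(\Af)$ acts on both by right translation. Explicitly, let $\phi$ have level $N$, and use strong approximation to write $h\in B^1(\Af)$ as $\beta u$ with $\beta\in B^1$ and $u\in N$. Then $(h\phi)(z)=\phi(\beta^{-1}z)$. We have $\cM^N=\BC(X(N))$ and $V^N=H^0(X(N),\Omega^1)$.

By a \emph{subfield} we always mean a field $E$ with $\BC\subsetneq E\subset\cM^N$ for some $N$. It is the function field of a curve $C_E$ dominated by $X(N)$. Let $g(E)$ be the genus of $C_E$, and let $W_E\subset V$ be its space of holomorphic differentials.

\begin{defn}
A subfield is \emph{Fuchsian} if it is the function field of $\Gamma\bsl\BH^*$ for a discrete subgroup $\Gamma\subset\PSL_2(\BR)$ containing some $\Gamma(N)$.
\end{defn}

\begin{lem}\label{up}
If $E\subset E'$ are subfields and $E$ is Fuchsian, then so is $E'$.
\end{lem}
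\begin{proof}
Let $E$ correspond to $\Gamma$. Choose $N$ with $\Gamma(N)\subset\Gamma$ and $E'\subset\cM^N$. Choose $\Gamma'\subset\Gamma(N)$ normal of finite index in $\Gamma$. Then apply Galois theory to the extension $\BC(\Gamma'\bsl\BH^*)/E$, whose group is $\Gamma/\Gamma'$.
\end{proof}

Let $v$ be a finite place at which $B$ splits, and let $H=B_v^1\simeq\SL_2(F_v)$. Below, $N^v$ denotes a compact open subgroup of $B^1(\Af^v)$. The \emph{fixer} of $E$ in $H$ is the group of elements that fix $E$ pointwise.

\begin{lem}\label{dense}
(1) A subgroup of $\PSL_2(\BR)$ that contains $\Gamma(N)$ with infinite index is dense.

(2) The fixer in $H$ of any subfield is compact and open.
\end{lem}
\begin{proof}
(1) Such a subgroup is not discrete. The Lie algebra of its closure is thus nonzero and normalized by a lattice, so it is $\mathfrak{sl}_2(\BR)$.

(2) The fixer $U$ of $E$ is clearly open. Choose $N^v$ fixing $E$. If $U$ were not compact, the image of $B^1\cap(U\times N^v)$ would be dense, by strong approximation and (1). But it fixes a nonconstant function on $\BH$.
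\end{proof}

Let $t$ be a Hecke function of level $U\subset H$, and let $N=U\times N^v$. On $\cM^N$ and $V^N$, the operator $T_t$ is induced by a correspondence on $X(N)$, which we also call $T_t$. It is equal to its transpose, and its local branches are hyperbolic isometries. It is the difference of two effective correspondences whose degrees add up to $\|t\|$.

\subsection{Volume and gonality}
For a lattice $\Gamma\subset\PSL_2(\BR)$, let $\vol(\Gamma)$ be the hyperbolic area of $\Gamma\bsl\BH$ divided by $2\pi$. For a subfield $E\subset\cM^N$, define
$$\mu(E)=\frac{\vol(\Gamma(N))}{[\cM^N:E]}.$$
This does not depend on $N$, and $\mu(E')=[E':E]\,\mu(E)$ for $E\subset E'$.

\begin{thm}[see \cite{Abr}]\label{gonality}
A nonconstant morphism $X(N)\to\BP^1$ has degree at least $\frac3{64}\vol(\Gamma(N))$.
\end{thm}

Indeed, if such a morphism has degree $e$, the inequality of Yang and Yau \cite{YY} gives $\lambda_1\cdot2\pi\vol(\Gamma(N))\leq8\pi e$, where $\lambda_1$ is the spectral gap of the Laplacian. Moreover $\lambda_1\geq3/16$ for all $F$, $B$ and $N$, by Gelbart--Jacquet \cite{GJ} and the Jacquet--Langlands correspondence \cite{Vig}.

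\begin{lem}\label{mu}
For every subfield $E$, we have $2g(E)-2\leq\mu(E)\leq\frac{64}3(g(E)+1)$.
\end{lem}
\begin{proof}
The first inequality follows from the Riemann--Hurwitz and Gauss--Bonnet formulas. For the second, compose $X(N)\to C_E$ with a map $C_E\to\BP^1$ of degree at most $g(E)+1$, and apply Theorem \ref{gonality}.
\end{proof}

\subsection{Automorphic representations}
We keep the place $v$ and the group $H$ of \S\ref{ss:tower}.

\begin{defn}
A vector $w\in V$ is \emph{pure at $v$} if the $H$-module that it generates is a subquotient of a direct sum of copies of $\sigma|_H$, for a single irreducible representation $\sigma$ of $\GL_2(F_v)$. A subfield $E$ is \emph{pure at $v$} if $W_E$ is spanned by vectors that are pure at $v$.
\end{defn}

The following proposition is the only place where the assumptions (a) and (b) are used.

\begin{prop}\label{pure}
In the situation of Theorem \ref{main}, the subfield $E=f^*\BC(C)$ is pure at $v_1$ and at $v_2$.
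\end{prop}
\begin{proof}
Let $v$ be $v_1$ or $v_2$. Fix a prime $\ell$ not below $v$ and an isomorphism $\ol\BQ_\ell\simeq\BC$. Compatibly in $K$, we have
\begin{equation}\label{H1}
H^1(X_{K,\ol F},\ol\BQ_\ell)=\bigoplus_\pi\pi^K\otimes\rho_\pi .
\end{equation}
Here $\pi$ runs over the finite parts of the cuspidal automorphic representations of $B^\times$ of weight two, and $\rho_\pi$ is an irreducible two-dimensional representation of $G_F$; see \cite{Car}, and \cite[\S3.2]{YZZ} together with \cite{Fal}. By Carayol's theorem \cite{Car}, the restriction of $\rho_\pi$ to a decomposition group at $v$ determines $\pi_v$, compatibly with twisting by characters.

Suppose that $X_K^0$, $C$ and $f$ are defined over a finite Galois extension $L/F$. Extending classes by zero to the other components, we view $M=f^*H^1(C,\ol\BQ_\ell)$ as a $G_L$-submodule of \eqref{H1}. We claim that $L$ can be chosen with the following property:
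\begin{itemize}
\item[$(*)$] if $\rho_\pi|_{G_L}$ and $\rho_{\pi'}|_{G_L}$ contain the same irreducible constituent of $M$, then $\pi'_v$ is a twist of $\pi_v$.
\end{itemize}

In case (a), take $L=kF'$ with $F'/F$ finite abelian. The group $\Gal(L/k)$ is a subgroup of $\Gal(F'/F)$, so it has an eigenvector in the nonzero space $\Hom_{G_L}(\rho_\pi,\rho_{\pi'})$. Hence $\Hom_{G_k}(\rho_\pi\otimes\chi,\rho_{\pi'})\neq0$ for some character $\chi$ of $\Gal(F'/F)$. Both representations are irreducible of the same dimension, and $G_k$ is normal in $G_F$. By Clifford's theorem their restrictions to $G_k$ are isomorphic. Since $G_k$ contains the decomposition groups at $v$, we get $(*)$.

In case (b), the de Franchis--Severi theorem shows that $C$ and $f$ are defined over $\ol\BQ$. Take $L$ so large that all endomorphisms of the Jacobian of $C$ are also defined over $L$. By Faltings' theorem \cite{Fal}, a one-dimensional constituent of $M$ would come from a simple factor of CM type. So all constituents of $M$ have dimension two. Then, for $\pi,\pi'$ as in $(*)$, the space $\Hom_{G_L}(\rho_\pi,\rho_{\pi'})$ is a line. The group $G_F$ acts on it by a character, so $\rho_{\pi'}$ is a twist of $\rho_\pi$. Again we get $(*)$.

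Group the terms of \eqref{H1} according to the twist class of $\pi_v$. By $(*)$, each $G_L$-isotypic part of $M$ lies in one of the resulting summands. So $M$ is the direct sum of its intersections with them. These summands are cut out by Hecke operators, so they are compatible with the Hodge decomposition, as is $M$. Hence $W_E=M^{1,0}$ is also the sum of its intersections with the summands.

In the limit over $K$, a vector in one summand generates an $H$-submodule of a direct sum of copies of a single $\pi_v|_H$. Restriction to the neutral components is $H$-equivariant, so the corresponding vector of $V$ is pure at $v$.
\end{proof}

\section{Descent of the level}

In this section we show that the operators of Proposition \ref{local} preserve every pure subfield of large volume. Then we prove the theorems in the introduction.

\subsection{From differentials to functions}
Let $v$ and $H$ be as in \S\ref{ss:tower}.

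\begin{prop}\label{commute}
Let $E$ be a subfield fixed by a compact open subgroup $U\subset H$, and let $t$ be a Hecke function of level $U$. If $T_tW_E\subset W_E$ and $\mu(E)>43\|t\|$, then $T_tE\subset E$.
\end{prop}
\begin{proof}
Choose $N=U\times N^v$ fixing $E$. Let $X=X(N)$, and let $d$ be the degree of $X\to C_E$. Let $Z$ be the correspondence $X\times_{C_E}X$. It acts on $\BC(X)$ as the trace to $E$, and on $H^0(X,\Omega^1)$ as $d$ times the orthogonal projection to $W_E$. The operator $T=T_t$ is self-adjoint and preserves $W_E$. So
$$D=ZT-TZ$$
acts as zero on $H^0(X,\Omega^1)$. By Abel's theorem, the linear equivalence class of $D(x)$ does not depend on $x\in X$.

We can write $D=D_+-D_-$ with $D_\pm$ effective of degree $d\|t\|$. For $x,y\in X$, the effective divisors
$$D_+(x)+D_-(y)\qquad\text{and}\qquad D_-(x)+D_+(y)$$
are linearly equivalent. Their degree is
$$2d\|t\|<\tfrac3{64}\,d\,\mu(E)=\tfrac3{64}\vol(\Gamma(N)).$$
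By Theorem \ref{gonality} they are equal. Thus the divisor $D(x)$ does not depend on $x$. As the components of $D$ dominate both factors, $D=0$. Therefore $T$ preserves $Z\BC(X)=E$.
\end{proof}

The function $t$ takes both signs. The next lemma lets us discard its values and keep only its support.

\begin{lem}\label{dedekind}
Let $h_1,\dots,h_r\in B^1(\Af)$ have distinct restrictions to a subfield $E$, and let $c_1,\dots,c_r\in\BQ^\times$. Assume that $(\sum c_ih_i)E\subset E$. Then, for every $\phi\in E$, all symmetric polynomials in $h_1\phi,\dots,h_r\phi$ lie in $E$.
\end{lem}
\begin{proof}
Let $\ol E$ be an algebraic closure of $\cM$, and let $s\in\Gal(\ol E/E)$. Then $\sum c_i\,s\circ h_i=\sum c_ih_i$ as maps $E\to\ol E$. Distinct field embeddings are linearly independent, so $s$ permutes the $h_i|_E$.
\end{proof}

\subsection{Noncompact and compact groups}
We first treat the case in which the support generates a noncompact group; compare \cite{CU}.

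\begin{prop}\label{noncompact}
Let $E$ be a subfield fixed by a compact open subgroup $U\subset H$. Let $\Sigma=\Sigma^{-1}\subset H$ be a compact bi-$U$-invariant set, and put $S=\sum_{h\in\Sigma/U}h$. If $SE\subset E$ and $\Sigma$ generates a noncompact group, then $E$ is Fuchsian.
\end{prop}
\begin{proof}
Let $N$, $X$, $d$ and $Z$ be as in the proof of Proposition \ref{commute}. The inclusion $SE\subset E$ means that $ZSZ=d\,SZ$. Transposing gives $ZSZ=d\,ZS$. Hence $SZ=ZS$.

Let $\omega$ be the hyperbolic area form on $X$, and let $r=|\Sigma/U|$. The branches of $S$ are isometries, so $S\omega=r\omega$. Write $Z\omega=\theta\omega$. The function $\theta$ is positive and continuous outside a finite set, and $\int\theta\omega=d\int\omega<\infty$. From $SZ\omega=ZS\omega$ we get $S\theta=r\theta$.

By concavity, $S\sqrt\theta\leq r\sqrt\theta$. Since $S$ equals its transpose, the two sides have the same integral against $\omega$. So equality holds, and strict concavity gives $\theta(y)=\theta(x)$ for almost all $x$ and all $y\in S(x)$. In other words, the lift of $\theta$ to $\BH$ is invariant under the group generated by $B^1\cap(\Sigma\times N^v)$. By strong approximation, this group maps onto the infinite set $\langle\Sigma\rangle/U$. By Lemma \ref{dense}, its image in $\PSL_2(\BR)$ is dense. Thus $\theta$ is constant.

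It follows that $\omega=d^{-1}Z\omega$ is the pullback of a form on $C_E$, away from finitely many points. Let $p:\BH\to C_E$ be the natural map, and let $z,z'$ lie in the same general fiber of $p$. There is a local biholomorphism $\gamma$ with $\gamma(z)=z'$ and $p\circ\gamma=p$. It preserves the hyperbolic area form, so it is an isometry and extends to an element of $\PSL_2(\BR)$. By analytic continuation, it belongs to
$$\Gamma=\{\gamma\in\PSL_2(\BR):p\circ\gamma=p\}.$$
So the general fibers of $p$ are $\Gamma$-orbits. The group $\Gamma$ contains $\Gamma(N)$, with finite index by Lemma \ref{dense}. Hence $\Gamma\bsl\BH^*\to C_E$ is an isomorphism.
\end{proof}

For a compact subgroup $P\subset B^1(\Af)$, let $e_P$ be the operator of averaging over $P$, acting on $\cM$ and $V$.

\begin{prop}\label{compact}
Let $E$ be a subfield with $e_PE\subset E$, and let $n$ be the number of distinct restrictions to $E$ of elements of $P$.

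(1) The set $E_0=e_PE=E\cap\cM^P$ is a subfield, $[E:E_0]=n$, and $W_{E_0}=e_PW_E$.

(2) If $g(E)\geq2$, then $n\leq42\,\mu(E)$.
\end{prop}
\begin{proof}
(1) Let $h_1,\dots,h_n\in P$ represent the distinct restrictions, so that $e_P=\frac1n\sum h_i$ on $E$. By Lemma \ref{dedekind}, for $\phi\in E$ the polynomial $\prod_i(Y-h_i\phi)$ has coefficients in $E\cap\cM^P=E_0$. So $[E:E_0]\leq n$. As the $h_i$ give $n$ distinct $E_0$-embeddings of $E$, equality holds, and these are all the embeddings. Thus $n\,e_P$ is the trace from $C_E$ to $C_{E_0}$, which is surjective on holomorphic differentials.

(2) The compositum $E'$ of the $h_iE$ is a subfield, and by the proof of (1) it is Galois over $E_0$. Since $g(E')\geq2$, Hurwitz's bound and Lemma \ref{mu} give
$$[E':E_0]\leq84(g(E')-1)\leq42\,\mu(E').$$
Now divide by $[E':E]$.
\end{proof}

Combining the two cases, we can lower the level at one place until the volume is bounded.

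\begin{prop}\label{oneplace}
Assume that the residue field at $v$ has odd cardinality $q$. Let $E$ be a subfield that is pure at $v$ and not Fuchsian. Then there is a compact open subgroup $P\subset H$ such that
$$e_PE\subset E\qquad\text{and}\qquad\mu(e_PE)\leq43\,q^{18}.$$
\end{prop}
\begin{proof}
The fixer of $E$ is a compact open subgroup $P\subset H$ with $e_PE\subset E$. Compact subgroups of $H$ have bounded volume, so we may choose a maximal such $P$. Let $E_0=e_PE$. If $P'\supset P$ is compact, then $e_{P'}E=e_{P'}E_0$. By maximality,
\begin{equation}\label{max}
e_{P'}E_0\not\subset E_0\quad\text{for every compact subgroup $P'\supsetneq P$ of $H$}.
\end{equation}
In particular, $P$ is the fixer of $E_0$ in $H$. By Proposition \ref{compact} (1), $E_0$ is pure at $v$. By Lemma \ref{up}, it is not Fuchsian.

Suppose that $\mu(E_0)>43q^{18}$. Let $t$ be the Hecke function of level $P$ given by Proposition \ref{local}. Every vector of $V^P$ that is pure at $v$ is an eigenvector of $T_t$. So $T_tW_{E_0}\subset W_{E_0}$, and Proposition \ref{commute} gives $T_tE_0\subset E_0$.

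Let $\Sigma$ be the support of $t$, and let $S=\sum_{h\in\Sigma/P}h$. Distinct cosets of $P$ have distinct restrictions to $E_0$. So $SE_0\subset E_0$ by Lemma \ref{dedekind}. By Proposition \ref{noncompact}, the group $P'$ generated by $\Sigma$ is compact. It strictly contains $P$, by Proposition \ref{local} (2).

For large $j$, the operator $(1+S)^j$ has the form $\sum_{h\in P'/P}c_hh$ with all $c_h>0$, and it preserves $E_0$. By Lemma \ref{dedekind} again, $e_{P'}E_0\subset E_0$. This contradicts \eqref{max}.
\end{proof}

\subsection{Proofs of Theorems \ref{main} and \ref{finite}}\label{ss:proofs}

\begin{proof}[Proof of Theorem \ref{main}]
Let $E=f^*\BC(C)$. It suffices to show that $E$ is Fuchsian. Indeed, $\Gamma_K$ fixes $E$, so it is then contained in the corresponding group $\Gamma$.

Suppose that $E$ is not Fuchsian. By Propositions \ref{pure} and \ref{oneplace}, for $i=1,2$ there is a compact open subgroup $P_i\subset B^1_{v_i}$ such that
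$$E_i:=e_{P_i}E\subset E,\qquad\mu(E_i)\leq43\,q_i^{18}.$$
By Proposition \ref{compact} (1), $n_i=[E:E_i]$ is the index of an open subgroup of $P_i$. The group $P_i$ is conjugate under $\GL_2(F_{v_i})$ to a subgroup of $\SL_2(\cO_{v_i})$. So the part of $n_i$ prime to $q_i$ divides $q_i^2-1$. As $q_1$ and $q_2$ are coprime,
$$\gcd(n_1,n_2)\leq(q_1q_2)^2.$$

Let $P=P_1\times P_2$. Then $e_P=e_{P_1}e_{P_2}=e_{P_2}e_{P_1}$, so $e_PE\subset E_1\cap E_2$. Hence $n=[E:e_PE]$ is divisible by $n_1$ and by $n_2$. By Proposition \ref{compact} (2),
$$n_1n_2\leq(q_1q_2)^2\,n\leq42\,(q_1q_2)^2\mu(E).$$
Therefore
$$\mu(E)^2=n_1n_2\,\mu(E_1)\mu(E_2)\leq42\cdot43^2\,(q_1q_2)^{20}\mu(E).$$
By Lemma \ref{mu}, $2g(E)-2\leq77658\,(q_1q_2)^{20}$. This contradicts $g(E)\geq g_0(q_1,q_2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
Let $C$ be a geometric component, of genus $g$, of a $B$-modular curve. It is dominated by a geometric component of some $X_K$, and both curves and the map are defined over $F^{\ab}$. The right translations by $B^\times(\Af)$ are defined over $F$ and permute the geometric components of the tower transitively. After conjugating $K$, we may therefore assume that this component is $X_K^0$.

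By Theorem \ref{main} (a) with $k=F$, we have $C\simeq\Gamma\bsl\BH^*$ for an arithmetic Fuchsian group $\Gamma$. By Lemma \ref{mu},
$$\vol(\Gamma)\leq\tfrac{64}3(g+1).$$
There are only finitely many conjugacy classes of arithmetic Fuchsian groups of bounded covolume, by Borel \cite{Bor}. This proves the first assertion. The second follows, since $B$ splits at almost all places.
\end{proof}

\begin{rmk}
The same proof works over any number field containing $F$. Let $k$ be its Galois closure over $F$, and choose $v_1,v_2$ split completely in $k$.
\end{rmk}

\begin{rmk}\label{twists}
Suppose that a $B$-modular curve $C$ has an involution over $F$, and let $C'$ be its twist by a quadratic extension $F'/F$. For small $K$, the field of constants of $X_K$ contains $F'$. So $X_K$ dominates $C_{F'}\simeq C'_{F'}$, and $C'$ is $B$-modular. This is why curves are counted over $\BC$ in Conjecture \ref{conj}.
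\end{rmk}

\begin{rmk}
Some lower bound on the genus is necessary in Theorem \ref{main}. Every elliptic curve over $\BQ$ is dominated by a modular curve, whereas Fuchsian subfields of genus one give only finitely many $j$-invariants, by Lemma \ref{mu} and \cite{Bor}. For $2\leq g<g_0$, our argument leaves Conjecture \ref{conj} open, because Proposition \ref{commute} needs $\mu(E)$ to be large.
\end{rmk}

\end{document}
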